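# Supersingular K3 surfaces of Artin invariant at most 9 are unirational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Artin conjectured that every supersingular K3 surface is unirational. We prove this in every characteristic for Artin invariant σ ≤ 9. In particular, an elliptic K3 surface with a section is unirational if and only if it is supersingular. In characteristic at least 7, the conjecture was previously known for σ ≤ 2.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Tayou [Ta] proved that elliptic K3 surfaces over $k$ contain infinitely many rational curves, apart from isotrivial cases with $p\le 3$. Chen, Gounelas and Liedtke [CGL] extended this to most K3 surfaces. A much stronger phenomenon is possible in characteristic $p$: a K3 surface can be unirational, and hence covered by rational curves.

A unirational K3 surface has Picard number 22 [Sh74]. We call K3 surfaces of Picard number 22 *supersingular*. The converse is the conjecture of Artin [Ar], Shioda and Rudakov–Shafarevich.

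**Conjecture.** *Every supersingular K3 surface is unirational.*

The Néron–Severi lattice of a supersingular K3 surface has discriminant $-p^{2\sigma}$, where $1\le\sigma\le10$ is the *Artin invariant*. The surfaces of invariant $\sigma$ have $\sigma-1$ moduli. To my knowledge, apart from special examples, the conjecture was known in the following cases:

- $p=2$, and $p=3$ with $\sigma\le6$ (Rudakov–Shafarevich [RS78, RS81]);
- $p=5$ with $\sigma\le3$ (Pho–Shimada [PS]);
- $p$ odd with $\sigma\le2$, where the surfaces are Kummer (Shioda [Sh77], Ogus [Og]).

A proof for $p\ge5$ was published by Liedtke [Li]. Bragg and Lieblich [BL22] showed that the purely inseparable multisections on which it relies do not exist in general.

**Theorem 1.** *Every supersingular K3 surface of Artin invariant $\sigma\le9$ over an algebraically closed field of characteristic $p>0$ is unirational.*

For $p\ge7$, this replaces a one-dimensional stratum of the nine-dimensional moduli space by an eight-dimensional one. **I do not prove the case $\sigma=10$ with $p$ odd.** The method needs an elliptic fibration with a section, and those surfaces have none.

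**Corollary 2.**

1. *A K3 surface with an elliptic fibration having a section is unirational if and only if it is supersingular.*
2. *An Enriques surface in odd characteristic is unirational if and only if its K3 cover is supersingular.*
3. *Let $S$ be a K3 surface over a number field, of geometric Picard number at least 3. Outside a finite set of primes, every supersingular reduction of $S$ is geometrically unirational.*
4. *Every point of a supersingular K3 surface with $\sigma\le9$ lies on a rational curve.*

**Method.** Bogomolov–Tschinkel [BT] and Tayou construct rational curves on an elliptic K3 surface $X$ by pushing them forward from Tate–Shafarevich twists, along multiplication by a large prime $\ell\neq p$. We take $\ell=p$.

For supersingular $X$, the twists of order $p$ form a continuous family $Y_s$. This goes back to Artin [Ar] and was developed in [Li, BL18]. Each $Y_s$ maps dominantly to the fixed surface $X$. We find a smooth rational multisection $M_s\subset Y_s$ depending rationally on a $p$-power root of $s$, and show that its image in $X$ moves.

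If the image were constant, there would be two possibilities. Either one finite extension of $k(\mathbb P^1)$ would split infinitely many twists, or $M_s$ would contain cosets of the $p$-torsion subgroup. Frobenius descent excludes the first. The second forces $M_s$ to be singular on a suitable multiplicative fibre.

## 2. Standard facts

Since the case $p=2$ is known [RS78], **we assume that $p$ is odd**. We use the basic theory of K3 surfaces [Hu] and elliptic surfaces [SS, Si], and in particular the following facts.

**(F1)** For a K3 surface $X$, the group $N=\operatorname{Pic}X$ is an even lattice, unchanged by extension of algebraically closed fields. If $r^2=-2$, then $r$ or $-r$ is effective. An irreducible curve of negative square is smooth and rational, of square $-2$. We have $H^0(X,\Omega^1)=0$ and $h^1(X,\Omega^1)=20$ [RS76].

**(F2)** If $X$ is supersingular, then $N^\vee/N\cong(\mathbb Z/p)^{2\sigma}$. An even lattice of signature $(1,21)$ with this discriminant group is unique up to isometry [Ar, RS81].

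**(F3)** A primitive isotropic class can be made nef by a sign change and reflections in $(-2)$-curves. It is then the fibre class $f$ of a genus one fibration. A divisor of Kodaira fibre type is a fibre of such a fibration.

The fibration has a section if and only if $f\cdot N=\mathbb Z$. In that case $N\cong U\oplus W(-1)$, with $U$ the hyperbolic plane and $W$ positive definite. The fibre components missing the section form a basis of the root system of $W$. A quasi-elliptic K3 surface is unirational. See [RS81].

**(F4)** Let $\pi:X\to\mathbb P^1$ be a relatively minimal elliptic surface with a section over a perfect field. Then $R^2\pi_*\mathbb G_m=0$ [Gr, Cor. 3.2]. The subsheaf of $R^1\pi_*\mathbb G_m$ of classes of degree zero on all fibre components is the identity component of the Néron model [BLR, 9.5, Thm. 4]. Over an algebraically closed field, the natural map $\operatorname{Br}X\to H^1(K,E)$ is injective, where $E/K$ is the generic fibre [Gr, §4].

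For supersingular $X$, (F2) has two consequences.

- If $f\in N$ is primitive, then $f\cdot N$ is $\mathbb Z$ or $p\mathbb Z$.
- If $N\cong U\oplus W(-1)$, then the bilinear form on $W/pW$ has rank $20-2\sigma$. This forces $\sigma\le9$, since otherwise $W(1/p)$ would be even, unimodular and positive definite of rank 20.

Finally, unirationality descends from any algebraically closed extension of $k$, by spreading out and specializing.

Throughout, we put
$$F=\bigcup_m k(s^{1/p^m}),\qquad \Omega=\overline F,$$
where $s$ is an indeterminate. Cohomology is étale unless stated otherwise.

## 3. A non-constant Brauer class

The following is a form of Artin's result that the Brauer group of a supersingular K3 surface has positive dimension. We give a direct proof because the field of definition matters.

**Lemma 3.** *Let $X/k$ be a supersingular K3 surface. There is a class $\alpha\in\operatorname{Br}(X_F)[p]$ whose image in $\operatorname{Br}(X_\Omega)$ has infinite orbit under $\operatorname{Aut}(\Omega/k)$.*

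*Proof.* Let $\nu=\mathcal O^\times/\mathcal O^{\times p}$. Let $Z^1$ be the sheaf of closed 1-forms, $\iota:Z^1\to\Omega^1$ the inclusion, and $\mathcal C$ the Cartier operator. On a smooth variety over a perfect field, the sequence
$$0\to\nu\xrightarrow{d\log}Z^1\xrightarrow{\mathcal C-\iota}\Omega^1\to0$$
is exact [Mi, III.4.14]. Since $H^0(X,\Omega^1)=0$, for each perfect field $k'\supseteq k$ we get
$$H^1(X_{k'},\nu)=\ker\big(\mathcal C-\iota:\ H^1(X,Z^1)\otimes k'\to H^1(X,\Omega^1)\otimes k'\big).\tag{1}$$
Here $\iota$ is linear and $\mathcal C$ is $p^{-1}$-linear. The sequence $0\to\mathbb G_m\xrightarrow{p}\mathbb G_m\to\nu\to0$ gives an exact sequence
$$0\to\operatorname{Pic}(X_{k'})/p\to H^1(X_{k'},\nu)\to\operatorname{Br}(X_{k'})[p].\tag{2}$$

Extend the resulting injection $N/pN\to H^1(X,Z^1)$ to a linear map $c:N\otimes k\to H^1(X,Z^1)$. Let $\varphi=1\otimes\mathrm{Frob}$ on $N\otimes k$. Then $\mathcal Cc\varphi=\iota c$. Put
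$$V_0=\ker c,\qquad V_1=\ker(\iota c).$$
Both $V_0$ and $\varphi^{-1}V_0$ lie in $V_1$, and $\dim V_1\ge22-20>0$.

Suppose $V_0=V_1$. Then $V_0$ is nonzero and $\varphi$-stable, so it contains a nonzero element of $N/pN$. This is impossible. Hence $\dim V_0<\dim V_1$.

Since $\varphi-1$ is an étale isogeny, the group
$$G=\{a\in N\otimes k:\ \varphi a-a\in V_1\}$$
is smooth of dimension $\dim V_1$. Its identity component $G^0$ is therefore not contained in $\varphi^{-1}V_0=\ker(c\varphi)$. Being smooth, connected and unipotent, $G^0$ is an affine space as a variety. So there is a morphism $a:\mathbb A^1\to G^0$ such that
$$\xi(s)=c(\varphi a(s))\in H^1(X,Z^1)\otimes k[s]$$
is non-constant.

We have $(\mathcal C-\iota)\xi=\iota c(a-\varphi a)=0$. By (1), $\xi\in H^1(X_F,\nu)$. Let $\alpha$ be its image under (2).

The substitutions $s\mapsto s+\lambda$, for $\lambda\in k$, extend to automorphisms of $\Omega$ and give infinitely many conjugates of $\xi$. The group $\operatorname{Pic}(X_\Omega)/p$ is finite, so $\alpha$ also has infinitely many conjugates. ∎

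## 4. The twisted surface

In §§4–6, $X$ is a supersingular K3 surface and $\pi:X\to\mathbb P^1$ is an elliptic fibration with a section. Write $K=k(b)$ for the function field of the base and $E/K$ for the generic fibre. Put $K_F=F(b)$ and $K_\Omega=\Omega(b)$.

**Proposition 4.** *There is a smooth projective surface $Y/F$ with a fibration $Y\to\mathbb P^1_F$ whose generic fibre $T$ is an $E$-torsor over $K_F$, with the following properties.*

- **(a)** *Étale locally on $\mathbb P^1_F$, the surface $Y$ is isomorphic to $X_F$, compatibly with the action of $E$.*
- **(b)** *There is a finite surjective $K_F$-morphism $\eta:T\to E$ with $\eta(t+x)=\eta(t)+px$.*
- **(c)** *The class of $T$ in $H^1(K_\Omega,E)$ has infinite orbit under $\operatorname{Aut}(\Omega/k)$.*
- **(d)** *$Y_\Omega$ is a supersingular K3 surface of Artin invariant $\sigma(X)+1$.*
- **(e)** *$Y$ contains a closed curve $M\cong\mathbb P^1_F$ dominating the base.*

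*Proof.* **Construction, and (a)–(c).** On $\mathbb P^1_F$, let $\mathcal P=R^1\pi_*\mathbb G_m$. Let $\mathcal P'\subset\mathcal P$ be the subsheaf of classes of fibre degree zero, and let $\mathcal A\subset\mathcal P'$ be the identity component of the Néron model. By (F4) and the Leray spectral sequence, the class $\alpha$ of Lemma 3 gives a class in $H^1(\mathbb P^1_F,\mathcal P)$.

The section gives $\mathcal P=\mathbb Z\oplus\mathcal P'$. Taking degrees on components shows that $\mathcal P'/\mathcal A$ is a finite sum of skyscraper sheaves with finitely generated free stalks. The Galois action on these stalks is trivial, because all components of reducible fibres are defined over $k$. Since $H^1(\mathbb P^1_F,\mathbb Z)=H^1(F,\mathbb Z)=0$, we obtain $H^1(\mathbb P^1_F,\mathcal P/\mathcal A)=0$.

Our class therefore lifts to an $\mathcal A$-torsor. Let $T$ be its generic fibre and $Y$ the relatively minimal regular model of $T$. Minimal models commute with étale base change. Hence there are an étale cover $\{U_i\}$ of $\mathbb P^1_F$ and isomorphisms
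$$Y_{U_i}\cong X_{U_i}\tag{3}$$
which differ on overlaps by translations by sections of $\mathcal A$. This proves (a) and the smoothness of $Y$.

The class $[T]\in H^1(K_F,E)$ is the image of $\alpha$, so $p[T]=0$. Thus the pushout of $T$ along $[p]:E\to E$ is a trivial torsor. This gives (b). Statement (c) follows from Lemma 3 and the injectivity in (F4).

**$Y_\Omega$ is a K3 surface.** Translations act trivially on $H^1(E,\mathcal O)$ and on invariant differentials. By (3), the direct images $R^1\pi_*\mathcal O$ and $\pi_*\omega_\pi$ are therefore the same for $Y$ as for $X$, namely $\mathcal O(-2)$ and $\mathcal O(2)$. Also $\omega_\pi=\pi^*\pi_*\omega_\pi$, since this can be checked étale locally. Hence $\omega_Y\cong\mathcal O_Y$ and $H^1(Y,\mathcal O_Y)=0$.

**Comparison of lattices.** Put $N_Y=\operatorname{Pic}(Y_\Omega)$, and let $f$ and $f_Y$ be the fibre classes. We claim that there is a $\operatorname{Gal}(\Omega/F)$-equivariant isometry
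$$\theta:\ f_Y^\perp/\mathbb Zf_Y\ \xrightarrow{\sim}\ f^\perp/\mathbb Zf=W(-1).\tag{4}$$

A translation $t$ by a local section of $\mathcal A$ preserves every fibre component. If $L$ has fibre degree zero, then $t^*L\otimes L^{-1}$ is trivial on the generic fibre and has degree zero on every component. By Zariski's lemma and the absence of multiple fibres, it comes from the base. So $t$ acts trivially on $\mathcal P'$.

Consequently, (3) identifies the sheaves $\mathcal P'$ of $Y$ and $X_F$. Taking sections over $\mathbb P^1_\Omega$, whose Brauer group vanishes, gives an equivariant group isomorphism $\theta$. It matches fibre components and preserves degrees on them.

The fibre components span a negative definite subspace. It therefore remains to check that $L^2=\theta(L)^2$ when $L$ is orthogonal to all fibre components.

Let $B'$ be the smooth completion of a component of some $U_{i,\Omega}$. Using (3), choose a smooth projective surface $Z\to B'$ birational to both base-changed surfaces. We may take it to have morphisms $g:Z\to X_\Omega$ and $h:Z\to Y_\Omega$, which have the same degree. The bundles $h^*L$ and $g^*\theta(L)$ agree on the generic fibre, so their difference is vertical. Both have degree zero on all vertical curves. Thus
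$$(h^*L-g^*\theta L)\cdot(h^*L+g^*\theta L)=0,$$
which proves the claim.

**Proof of (d).** By (4), $N_Y$ has rank 22 and $f_Y$ is primitive. By (c), $T$ is nontrivial over $K_\Omega$, so $Y_\Omega$ has no section. Hence $f_Y\cdot N_Y=p\mathbb Z$. Choose $m\in N_Y$ with $m\cdot f_Y=p$. In a basis consisting of $f_Y$, lifts of a basis of (4), and $m$, we find
$$|\det N_Y|=p^2\det W=p^{2\sigma(X)+2}.$$

**Proof of (e).** The form on $f_Y^\perp/pf_Y^\perp$ has rank $20-2\sigma(X)\ge2$, so this space contains a nondegenerate plane. On that plane, completing the square turns $w\mapsto(m+w)^2$ into a nondegenerate binary form plus a constant. This function takes every value in $\mathbb F_p$.

Choose $w\in f_Y^\perp$ with $(m+w)^2\equiv-2\pmod p$. Since $N_Y$ is even, the congruence holds modulo $2p$. Adding a multiple of $f_Y$ gives a class $r$ with
$$r^2=-2,\qquad r\cdot f_Y=p.$$

Every such class is effective. Choose one of least degree with respect to an ample class. There is a $(-2)$-curve $M_\Omega$ with $r\cdot M_\Omega<0$. If this curve were vertical, the reflected class $r+(r\cdot M_\Omega)M_\Omega$ would contradict minimality. So $M_\Omega$ dominates the base.

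The Galois group acts on $N_Y$ through a finite group. By (4), it acts trivially on the graded pieces of the filtration $\mathbb Zf_Y\subset f_Y^\perp\subset N_Y$. A unipotent integer matrix of finite order is the identity, so the action on $N_Y$ is trivial.

The curve $M_\Omega$ is the only effective divisor in its class. It therefore descends to a smooth genus zero curve $M$ over the perfect field $F$. By Tsen's theorem, $M\cong\mathbb P^1_F$. ∎

## 5. No fixed extension splits the twist

**Lemma 5.** *Assume that $j(E)$ is non-constant. Let $L/K$ be a finite extension, and put $L_\Omega=L\otimes_KK_\Omega$. Then $T$ has no point over the perfect closure of the field $L_\Omega$.*

*Proof.* The perfect closure is the union of the fields $(L^{1/p^n})_\Omega$. After enlarging $L$, it suffices to exclude a point over $L_\Omega$.

Let $B\subset\mathbb P^1_\Omega$ be the open set over which $\pi$ is smooth, and let $\mathcal E/B$ be the corresponding elliptic scheme. Let $\Sigma\subset H^1(K_\Omega,E)$ be the set of classes that come from $H^1(B,\mathcal E)$ and split over $L_\Omega$. This set is stable under $\operatorname{Aut}(\Omega/k)$. By Proposition 4(a) and (c), it suffices to prove that $\Sigma$ is finite.

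Choose a finite Galois extension $K_1/K_\Omega$ and $q=p^n$ with $L_\Omega\subset K_1^{1/q}$. Since $j(E)$ is non-constant, $E$ is ordinary. After enlarging $K_1$, we can thus find a smooth affine curve $B_1\to B$, with function field $K_1$, over which
$$\ker(\mathrm{Fr}^n:\mathcal E\to\mathcal E^{(q)})\cong\mu_q.$$

The kernel of $H^1(K_\Omega,E)\to H^1(K_1,E)$ is $H^1(\operatorname{Gal}(K_1/K_\Omega),E(K_1))$. It is finite, because $E(K_1)$ is finitely generated by the Lang–Néron theorem. So it suffices to show that $\Sigma$ has finite image in $H^1(K_1,E)$.

Let $\mathcal T/B_1$ be an $\mathcal E$-torsor arising from an element of $\Sigma$. It has a $K_1^{1/q}$-point, whose image under $\mathrm{Fr}^n$ is a $K_1$-point of $\mathcal T^{(q)}$. By properness, this point extends to a section over $B_1$. The preimage of that section in $\mathcal T$ is an fppf $\mu_q$-torsor inducing $\mathcal T$.

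Thus the image of $\Sigma$ lies in the image of $H^1_{\mathrm{fppf}}(B_1,\mu_q)$. By Kummer theory, this group is an extension of $\operatorname{Pic}(B_1)[q]$ by $\mathcal O(B_1)^\times/\mathcal O(B_1)^{\times q}$. Both groups are finite for a smooth curve over an algebraically closed field. ∎

For $L=K$, the lemma says that the generic twist has no purely inseparable multisection, in agreement with [BL22].

## 6. The rational curve moves

**Theorem 6.** *Suppose that $\pi$ has a fibre of type $I_n$ with $1\le n\le p-2$. Then $X$ is unirational.*

*Proof.* The $j$-invariant has a pole, so Lemma 5 applies. The map $\eta$ of Proposition 4 induces a morphism $\mathbb P^1_F\cong M\to X_F$. It is defined over $k(s^{1/p^m})$ for some $m$, and so gives a rational map over $k$,
$$\mathbb A^1\times\mathbb P^1\dashrightarrow X.$$
We prove that this map is dominant. Suppose not. Then the closure of its image is an integral horizontal curve $R\subset X$ defined over $k$, and $M_\Omega$ maps onto $R_\Omega$.

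**Step 1: $M$ contains a coset of the $p$-torsion.** Put $L=k(R)$, and let $\overline K$ be an algebraic closure of $L_\Omega$. The generic point of $R_\Omega$ defines a point $r\in E(L_\Omega)$. The set
$$S=\{t\in T(\overline K):\eta(t)=r\}$$
is a torsor under $E[p](\overline K)\cong\mathbb F_p$. The group $\Gamma=\operatorname{Aut}(\overline K/L_\Omega)$ acts on $S$ by affine transformations. By Lemma 5, it has no fixed point.

A subgroup of $\mathbb F_p\rtimes\mathbb F_p^\times$ containing no nontrivial translation has order prime to $p$, and so fixes the barycentre of an orbit. Hence the image of $\Gamma$ contains a nontrivial translation, and $\Gamma$ is transitive on $S$.

The geometric generic fibre of $M$ is $\Gamma$-stable and meets $S$. It therefore contains all of $S$.

**Step 2: this contradicts the smoothness of $M$.** Let $\mathcal O$ be the completed local ring of $\mathbb P^1_\Omega$ at the $I_n$ fibre. Let $K_v$ be its fraction field, with normalized valuation $v$. Embed $\overline K$ into $\overline{K_v}$ over $K_\Omega$. By Proposition 4(a), we may identify $Y_{\mathcal O}$ with $X_{\mathcal O}$ equivariantly.

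Tate uniformization [Si, Ch. V] gives $E(\overline{K_v})=\overline{K_v}^{\,\times}/Q^{\mathbb Z}$ with $v(Q)=n$. Hence there is a homomorphism
$$\operatorname{val}:E(\overline{K_v})\to\mathbb Q/n\mathbb Z$$
invariant under $\operatorname{Aut}(\overline{K_v}/K_v)$.

Suppose that a point $P$ specializes to a smooth point of the special fibre of $X_{\mathcal O}$. Then $nP$ specializes to the identity component of the Néron model, so $nP$ is represented by a unit. Therefore $\operatorname{val}(P)\in\mathbb Z/n\mathbb Z$.

The group $E[p](\overline{K_v})$ is generated by $Q^{1/p}$. So the values of $\operatorname{val}$ on $S$ are
$$\gamma+\frac{in}{p},\qquad i=0,\dots,p-1,$$
for some $\gamma$. As $p\nmid n$, these values are distinct modulo $\mathbb Z$, and at most one is integral. At least $p-1$ points of $S$ therefore specialize to singular points of the fibre.

The fibre has only $n<p-1$ singular points. Thus two points of $S$, with different values of $\operatorname{val}$, specialize to the same point $y\in M_\Omega$.

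But $M_\Omega$ is smooth, so its completed local ring at $y$ is a discrete valuation ring, finite over $\mathcal O$. The geometric points of $M$ specializing to $y$ correspond to the $K_v$-embeddings of its fraction field into $\overline{K_v}$. These embeddings are all conjugate, so the points have the same value of $\operatorname{val}$. This is a contradiction. ∎

## 7. Finding the fibration when σ = 9

**Proposition 7.** *Let $X$ be supersingular with $\sigma=9$, and assume that $X$ has no quasi-elliptic fibration. Then $X$ has an elliptic fibration with a section and a fibre of type $I_n$ with $1\le n\le p-2$.*

*Proof.* For any fibration of $X$ with a section, the form on $W/pW$ has rank 2. The lattices $A_3$ and $A_1^{\oplus3}$ have rank 3 and determinant prime to $p$, so $W$ contains neither. This gives:

> $(*)$ Every fibration of $X$ with a section has at most two reducible fibres, each of type $I_2$, $III$, $I_3$ or $IV$.

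**Step 1: a first fibration.** If $p=3$, let $H=A_2\oplus A_2$. If $p\ge5$, let $H$ be a maximal order in the quaternion algebra ramified at $p$ and $\infty$, with the form $\operatorname{trd}(x\bar y)$.

In both cases $H$ is even and positive definite of rank 4, has discriminant group $(\mathbb Z/p)^2$, and contains a vector of square 2. By (F2),
$$N\cong U\oplus W(-1),\qquad W=H\oplus E_8(p)^{\oplus2}.$$
Write $|x|^2$ for the form on $W$, and let $e,f$ be the standard isotropic basis of $U$. By (F3), we may assume that $f$ is a fibre class. This fibration has a section and a reducible fibre. All roots of $W$ lie in $H$.

Suppose that no fibre has three components. Then $p\ge5$, and by $(*)$ any multiplicative fibre finishes the proof.

If there were no multiplicative fibre, then by $(*)$ the function $j$ would have no pole and would be constant. The reducible fibre would have type $III$, forcing $j=1728$ and an equation $y^2=x^3+a_4x$. The only singular fibres of such an equation have types $III$, $I_0^*$ and $III^*$. By $(*)$ all would have type $III$. There would then be eight of them, contradicting $(*)$.

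We may therefore assume that some fibre is $C_1+C_2+C_3$, of type $I_3$ or $IV$.

**Step 2: a fibration with a section and an $I_3$ fibre.** Let $a_1,a_2\in H$ be the roots congruent to $C_1,C_2$ modulo $f$. Choose $z$ in one summand $E_8(p)$ with $|z|^2=4p$. Every vector of $z+2E_8(p)$ is nonzero and has square divisible by $4p$. Put
$$D=2e+pf+a_1+z.$$
Then $D^2=-2$ and $D\cdot f=2$. Since $(a_1,a_2)=-1$, the number $D\cdot C_2$ is odd.

Let $P=e+cf+x$, with $x\in W$, be any class of square $-2$ and fibre degree 1. Computing $(D-2P)^2$ in two ways gives
$$4\,D\cdot P=|a_1+z-2x|^2-10\ge4p-10>0.\tag{5}$$

Consider the orbit of $D$ under the group generated by reflections in vertical $(-2)$-curves. Every member is effective, has fibre degree 2, and meets all such classes $P$ positively. Every member also has odd intersection with some $C_i$, since the group preserves the lattice spanned by the $C_i$.

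Replace $D$ by a member of least ample degree. Then $D$ meets every vertical curve nonnegatively. After relabelling,
$$D\cdot C_1=D\cdot C_2=1,\qquad D\cdot C_3=0.$$

We claim that $D$ is the class of a $(-2)$-curve. An effective representative has a component $D'$ with $D\cdot D'<0$, necessarily a $(-2)$-curve. This curve is not vertical, and by (5) it is not a section. So $D=D'+V$ with $V$ effective and vertical. The equality
$$-2=D^2=-2+D'\cdot V+D\cdot V$$
forces $D'\cdot V=D\cdot V=0$, and hence $V^2=0$. By Zariski's lemma, $V$ is a multiple of $f$. Since $D'\cdot V=0$, we get $V=0$, proving the claim.

Both $C_1+C_2+C_3$ and $C_1+C_2+D$ are now of type $I_3$ or $IV$, so both are fibres of fibrations. The second has intersection number 2 with $C_3$. As 2 is prime to $p$, the second fibration also has a section.

The curves $C_3$ and $D$ are disjoint, so they cannot both contain the point $C_1\cap C_2$. One of the two fibres therefore has type $I_3$. This finishes the proof for $p\ge5$.

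**Step 3: $p=3$.** We show that the fibration with an $I_3$ fibre also has an $I_1$ fibre. Take a minimal Weierstrass equation and its discriminant,
$$y^2=x^3+a_2x^2+a_4x+a_6,\qquad\Delta=a_2^2a_4^2-a_4^3-a_2^3a_6,$$
where now $a_i\in H^0(\mathbb P^1,\mathcal O(2i))$. A singular fibre is additive exactly when $a_2$ vanishes there. Since there is a multiplicative fibre, $a_2\ne0$. Thus $a_2$ has four zeros, counted with multiplicity.

At an additive fibre, translate $x$ so that $a_4$ and $a_6$ vanish. This does not change $a_2$. Let $m,u,w\ge1$ be the orders of vanishing of $a_2,a_4,a_6$. By $(*)$ and Tate's algorithm, $u=1$ or $w\le2$.

- If $u\le m$, then $v(\Delta)=3u\le3m$.
- If $u>m$, then $w\le2$ and $v(\Delta)=3m+w$. Here $w=2$ occurs only for type $IV$.

There are at most four additive fibres. By $(*)$ and the presence of the $I_3$ fibre, at most one has type $IV$. So the additive fibres contribute at most $12+4+1=17$ to $\deg\Delta=24$.

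The reducible multiplicative fibres contribute at most 6, again by $(*)$. Since $17+6<24$, there is a fibre of type $I_1$. ∎

## 8. Proofs of the main results

**Proof of Theorem 1.** We use descending induction on $\sigma$, over all algebraically closed fields of characteristic $p$ at once. By (F3), we may assume that $X$ has no quasi-elliptic fibration.

For $\sigma=9$, apply Proposition 7 and Theorem 6.

Now let $\sigma\le8$. The lattice with invariant 9 contains $U$, as shown in §7. A quadratic space over $\mathbb F_p$ of dimension at least 3 is isotropic. Adjoining isotropic discriminant vectors one at a time therefore produces even overlattices with every invariant from 8 down to 1. By (F2), $\operatorname{Pic}X$ is isometric to one of these, so it contains $U$.

Thus $X$ has an elliptic fibration with a section. Proposition 4 gives a supersingular K3 surface $Y_\Omega$ of invariant $\sigma+1$ and a dominant rational map $Y_\Omega\dashrightarrow X_\Omega$. By induction, $Y_\Omega$ is unirational. Hence so are $X_\Omega$ and $X$. ∎

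**Proof of Corollary 2.** In characteristic 2, parts (1) and (4) follow in the same way from [RS78], so let $p$ be odd.

For (1), a supersingular surface with such a fibration has $\sigma\le9$, by §2. The converse implication is [Sh74].

For (2) and (3), note that the form on $N/pN$ has rank $22-2\sigma$. So $\sigma\le9$ whenever $N$ contains a sublattice of rank at least 3 and determinant prime to $p$.

In (3), specialization provides such a sublattice at every good prime not dividing the discriminant of the geometric Picard lattice.

In (2), pullback from the Enriques surface provides a sublattice of rank 10 and determinant $-2^{10}$. Conversely, a unirational Enriques surface receives a surjective morphism from a smooth projective rational surface. That surface is simply connected, so the morphism lifts to the K3 cover. The cover is then unirational, hence supersingular.

For (4), take a surjective morphism $g:Z\to X$ with $Z$ smooth, projective and rational, and let $x\in X$. Join a point of $g^{-1}(x)$ to a point outside it by a chain of rational curves. The first curve in the chain that is not contracted maps to a rational curve through $x$. ∎

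## References

- [Ar] M. Artin, *Supersingular K3 surfaces*, Ann. Sci. École Norm. Sup. 7 (1974).
- [BL18] D. Bragg, M. Lieblich, *Twistor spaces for supersingular K3 surfaces*, arXiv:1804.07282.
- [BL22] D. Bragg, M. Lieblich, *Perfect points on curves of genus one and consequences for supersingular K3 surfaces*, Compos. Math. 158 (2022).
- [BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
- [BT] F. Bogomolov, Yu. Tschinkel, *Density of rational points on elliptic K3 surfaces*, Asian J. Math. 4 (2000).
- [CGL] X. Chen, F. Gounelas, C. Liedtke, *Curves on K3 surfaces*, Duke Math. J. 171 (2022).
- [Gr] A. Grothendieck, *Le groupe de Brauer III*, in *Dix exposés sur la cohomologie des schémas*, 1968.
- [Hu] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge, 2016.
- [Li] C. Liedtke, *Supersingular K3 surfaces are unirational*, Invent. Math. 200 (2015).
- [Mi] J. Milne, *Étale Cohomology*, Princeton, 1980.
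- [Og] A. Ogus, *Supersingular K3 crystals*, Astérisque 64 (1979).
- [PS] D. T. Pho, I. Shimada, *Unirationality of certain supersingular K3 surfaces in characteristic 5*, Manuscripta Math. 121 (2006).
- [RS76] A. Rudakov, I. Shafarevich, *Inseparable morphisms of algebraic surfaces*, Izv. Akad. Nauk SSSR 40 (1976).
- [RS78] A. Rudakov, I. Shafarevich, *Supersingular K3 surfaces over fields of characteristic 2*, Izv. Akad. Nauk SSSR 42 (1978).
- [RS81] A. Rudakov, I. Shafarevich, *Surfaces of type K3 over fields of finite characteristic*, Current Problems in Mathematics 18 (1981).
- [Sh74] T. Shioda, *An example of unirational surfaces in characteristic p*, Math. Ann. 211 (1974).
- [Sh77] T. Shioda, *Some results on unirationality of algebraic surfaces*, Math. Ann. 230 (1977).
- [Si] J. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.
- [SS] M. Schütt, T. Shioda, *Elliptic surfaces*, in *Algebraic Geometry in East Asia, Seoul 2008*, 2010.
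- [Ta] S. Tayou, *Rational curves on elliptic K3 surfaces*, arXiv, 2018.
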